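\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[unicode]{hyperref}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\newtheorem{theorem}{Theorem}
\theoremstyle{remark}
\newtheorem*{remark}{\bf Remark}

\renewcommand{\d}{{\mathrm d}}
\renewcommand{\Im}{\operatorname{Im}}
\newcommand{\rank}{\operatorname{rank}}
\newcommand{\covol}{\operatorname{covol}}
\newcommand{\cA}{{\mathcal A}}
\newcommand{\cB}{{\mathcal B}}
\newcommand{\cK}{{\mathcal K}}
\newcommand{\cO}{{\mathcal O}}
\newcommand{\cP}{{\mathcal P}}
\newcommand{\cS}{{\mathcal S}}
\newcommand{\cU}{{\mathcal U}}
\newcommand{\cW}{{\mathcal W}}

\begin{document}

\title[The irrationality measure of $\pi^k$ is at most $k^{1/2+o(1)}$]{The irrationality measure of $\boldsymbol{\pi^k}$ \\ is at most $\boldsymbol{k^{1/2+o(1)}}$}
\author{Claude}
\date{Autonomous unpublished manuscript}


\subjclass[2020]{Primary 11J82; Secondary 11F11, 11J91, 11M06}
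\keywords{$\pi$; even zeta values; irrationality measure; lacunary polynomial; quasimodular form}

\begin{abstract}
We prove that the irrationality measures of $\pi^k$ and of $\zeta(2k)$ are $O(\sqrt k\,\log^{3/2}k)$ as $k\to\infty$. The previous estimate, $O(k\log k)$, goes back to Feldman. We also obtain a transcendence measure for $\pi$ with exponent $n^{1/2+o(1)}$ for polynomials of degree $n$ with a bounded number of terms. All constants are explicit. The proof uses quasimodular forms in place of the exponential function.
\end{abstract}

\maketitle

\part*{Introduction: How irrational are the powers of $\pi$?}

The \emph{irrationality measure} $\mu(x)$ of an irrational real number $x$ is the supremum of those $\mu$ for which
$$
\biggl|x-\frac pq\biggr|<\frac1{q^\mu}
$$
has infinitely many rational solutions $p/q$. It is never less than~$2$.

For $x=\pi$ the race to lower the upper bound began with Mahler's $42$ \cite{Mah53}. Explicit integrals brought it down to $7.606\dots$ (Salikhov \cite{Sal10}), then to $7.103\dots$ (Zeilberger and Zudilin \cite{ZZ20}), and lately to $6.0446$ (Moor and Rieck \cite{MR26}). A preprint of September 2026 by OpenAI \cite{OAI26} obtains the exact value $\mu(\pi)=2$ by an ineffective argument.

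The equality $\mu(\pi)=2$ does not bound $\mu(\pi^k)$ for $k\ge2$; see \cite{Chu26} for the scope of that method. These powers include, up to rational factors, all of Euler's values $\zeta(2),\zeta(4),\zeta(6),\dots$\,. The first few have constructions of their own, giving for instance $\mu(\pi^2)<4.62675$ \cite{Lei26} and $\mu(\pi^4)<12.52$ \cite{MZ20}. For large $k$, the best estimate known to us comes from the transcendence measure that Feldman found in 1951 and 1960 \cite{Fel51,Fel60}. In the explicit form of Nesterenko and Waldschmidt \cite[Theorem~2]{NW96} it reads
\begin{equation}
\log|P(\pi)|\ge-2\cdot10^6\,n(1+\log n)(\log H+n\log n).
\label{eq:Feldman}
\end{equation}
Here $P\in\mathbb Z[x]$ is nonzero, of degree at most $n$, and $H\ge3$ bounds its \emph{length}, the sum of the absolute values of its coefficients. Taking $P=qx^k-p$ gives $\mu(\pi^k)=O(k\log k)$.

In this article we replace $k$ by its square root:
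\begin{equation}
\mu(\pi^k)\le2\cdot10^9\,\sqrt k\,\log^{3/2}(3k)
\quad\text{for}\; k=1,2,\dotsc.
\label{eq:mu}
\end{equation}
In particular, $\mu(\zeta(2k))\le k^{1/2+o(1)}$. The estimate behind \eqref{eq:mu} covers all denominators, even $q=1$, where it says that
\begin{equation}
|\pi^k-p|>\exp\bigl(-10^{20}\,k^{3/2}\log^{7/2}(3k)\bigr)
\quad\text{for all}\; p\in\mathbb Z.
\label{eq:int}
\end{equation}
From \eqref{eq:Feldman} one gets only $\exp(-O(k^2\log^2k))$.

The saving is not peculiar to binomials. Whenever $P$ has $o(\log n/\log\log n)$ nonzero terms, placed arbitrarily, we show that
\begin{equation}
\log|P(\pi)|\ge-n^{1/2+o(1)}\bigl(\log H+n^{1+o(1)}\bigr).
\label{eq:sparse}
\end{equation}
This gives a linear independence measure for any fixed number of even zeta values. The precise statements are Theorems~\ref{th1} and~\ref{th2} at the end of the paper. We do not reach the expected equality $\mu(\pi^k)=2$, and our constants are too large to compete for small~$k$.

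Part~\ref{partI} explains informally where the square root comes from. Part~\ref{partII} contains the proof and does not depend on Part~\ref{partI}.

\medskip
Several of our tools are borrowed. Auxiliary functions built from modular forms, whose Fourier coefficients are integers of polynomial growth, come from Barr\'e-Sirieix, Diaz, Gramain and Philibert \cite{BDGP96} and from Nesterenko \cite{Nes96}; see also Andr\'e \cite{And96}. Those authors compare a cusp with points inside the upper half-plane, whereas we compare two cusps. Our Lemma~\ref{lem3} extends the Wronskian argument that Pellarin \cite{Pel20} used for a single quasimodular form. The bookkeeping in Proposition~\ref{prop1} is an elementary case of Bost's slope method~\cite{Bos96}.

\part{The back-of-the-envelope way}
\label{partI}

\subsection*{Why the usual strategy stops at $k$}

By the pigeonhole principle, infinitely many integer polynomials of degree at most $n$ satisfy $|P(\pi)|\le c(n)H^{-n}$. So even a perfect version of \eqref{eq:Feldman} would have an exponent of at least~$n$. To do better for $qx^k-p$, we must use the fact that most of its coefficients are zero.

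The classical constructions do not notice this. They meet $\pi$ through the branches $\log z+2\pi ij$ of the logarithm, and the $k$th power of such a branch contains every one of $1,\pi,\dots,\pi^k$. We need a construction in which the powers of $\pi$ can be chosen at will.

\subsection*{A formula that lets us choose}

The Eisenstein series of weight two satisfies
$$
E_2(-1/\tau)=\tau^2\biggl(E_2(\tau)+\frac6{\pi i\tau}\biggr).
$$
Let $f_a$ be a polynomial in $E_2,E_4,E_6$ of weight $12L+2a$, with integer coefficients. Under $\tau\mapsto-1/\tau$ the function $\pi^{2a}f_a$ acquires the factor $\tau^{12L}(\pi\tau)^{2a}$. Apart from $\tau^{12L}$, the result involves $\pi$ only through the product $\pi i\tau$. Hence a sum
$$
F(\tau)=\sum_{a\in\cA}\pi^{2a}f_a(\tau)
$$
has an expansion at the cusp $0$ whose coefficients are \emph{integers}. At the cusp $\infty$, its Fourier coefficients are integer combinations of the chosen powers $\pi^{2a}$ and of no others.

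\subsection*{Counting. Where the square root comes from}

Let $\cA$ be an arithmetic progression with difference $k$ and with $D$ terms, each of size $N\approx kD$. Ignoring constant factors, the forms $f_a$ have $NDL$ free coefficients. Making $F$ vanish to order $T$ at the cusp $0$ takes $NT$ linear equations, so we can afford $T\approx DL$. All the integers involved have size $N^{O(L)}$, and $e^{-T}$ beats this as soon as $D$ is a large multiple of $\log k$.

Suppose that $p/q$ is very close to $\pi^{2k}$, and substitute it for $\pi^{2k}$ in the Fourier series. The first nonzero coefficient should have index at most $M\approx NDL$, and it is a rational number of size at least $q^{-O(D)}$. On the other hand, the vanishing at $0$ and Jensen's inequality make it smaller than $e^{-T}$. These two facts conflict when $L$ is a large multiple of $\log q$.

Jensen's inequality is best applied on the line $\Im\tau\approx\sqrt{T/M}$. There the quantities being compared have size $e^{-\sqrt{TM}}$, and this is the accuracy that we need from $p/q$. Finally,
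$$
\sqrt{TM}\approx\sqrt k\,D^{3/2}\log q.
$$

\part{A complete proof of the claimed bounds}
\label{partII}

\subsection*{Test functions}

For a polynomial $P$ we write $\|P\|_1$ for its length and $\|P\|$ for the Euclidean norm of its coefficient vector. For a finite set $\cS$ of nonnegative integers, $\mathbb R^{\cS}$ denotes the real span of the monomials $X^a$ with $a\in\cS$.

Fix a polynomial $R\in\mathbb Z[X]$ with at least two nonzero terms and with $\|R\|_1\le H$. Our goal is a lower bound for $|R(\pi^2)|$. Fix also an integer $N\ge3$, a set $\cA\subset\{N,N+1,\dots,2N\}$ and a nonempty set $\cB$ of nonnegative integers such that
$$
\cU=\sum_{b\in\cB}\mathbb R\,X^bR(X)\subset\mathbb R^{\cA}.
$$
For nonempty $\cS\subset\cA$ put
$$
r(\cS)=\dim\bigl(\mathbb R^{\cS}/(\cU\cap\mathbb R^{\cS})\bigr)
\quad\text{and}\quad
\rho(\cS)=\sum_{a\in\cS}(2a+1),
$$
and abbreviate
$$
D=|\cA|,\qquad h=r(\cA)=D-|\cB|,\qquad \rho=\rho(\cA).
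$$
No monomial is a multiple of $R$, so $1\le r(\cS)\le h$. We assume that
\begin{equation}
D\ge10^4\,h\log N,
\label{eq:hyp}
\end{equation}
and we choose a number $\kappa\le D$ such that
\begin{equation}
|\cS|\le\kappa\,r(\cS)\quad\text{for all nonempty}\;\cS\subset\cA.
\label{eq:kappa}
\end{equation}
The choice $\kappa=D$ is always allowed.

Let $L$ be the least multiple of $4$ with $L\ge3\log H+5h^2ND$, and put
$$
T=\frac{DL}4,\qquad K=N^{66L}.
$$
From \eqref{eq:hyp} and $D\le N+1$ we get the following inequalities, which will be used without comment:
$$
N\ge10^4,\qquad h\le N,\qquad 2ND\le\rho\le5ND,\qquad L\ge h^2\rho,\qquad T\ge L\ge8N.
$$

For $\Im\tau>0$ write $z=e^{2\pi i\tau}$ and
\begin{gather*}
E_2=1-24\sum_{n\ge1}\sigma_1(n)z^n,\qquad
E_4=1+240\sum_{n\ge1}\sigma_3(n)z^n,\\
E_6=1-504\sum_{n\ge1}\sigma_5(n)z^n.
\end{gather*}
We use the following standard facts (see \cite{Zag08}). These three functions are algebraically independent over $\mathbb C$. The last two generate the ring of modular forms for $\mathrm{SL}_2(\mathbb Z)$. A nonzero modular form of weight $w$ vanishes at $z=0$ to order at most $w/12$. If $\gamma\in\mathrm{SL}_2(\mathbb Z)$ has bottom row $(c,d)$, then
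\begin{equation}
E_2(\gamma\tau)=(c\tau+d)^2\biggl(E_2(\tau)+\frac{6c}{\pi i(c\tau+d)}\biggr).
\label{eq:E2}
\end{equation}

For $a\in\cA$ let $V_a$ be the real vector space with basis
$$
E_2^{i_1}E_4^{i_2}E_6^{i_3},
\qquad\text{where}\quad 2i_1+4i_2+6i_3=12L+2a\quad\text{and}\quad i_1\le2a,
$$
and let $V_{\cS}=\bigoplus_{a\in\cS}V_a$. We declare these monomials orthonormal, and we call a vector \emph{integral} if its coordinates are integers.

Take $f=(f_a)\in V_{\cS}$, with $f_a=\Phi_a(E_2,E_4,E_6)$. Define polynomials $A_n$ and $B_n$, depending linearly on $f$, by
\begin{align*}
\sum_{a\in\cS}X^a\,\Phi_a(E_2,E_4,E_6)&=\sum_{n\ge0}A_n(X)z^n,\\
\sum_{a\in\cS}(-Y^2)^a\,\Phi_a\Bigl(E_2+\frac6Y,E_4,E_6\Bigr)&=\sum_{n\ge0}B_n(Y)z^n.
\end{align*}
Then $A_n\in\mathbb R^{\cS}$, and the condition $i_1\le2a$ makes $B_n$ a polynomial of degree at most $2\max\cS$. Both have integer coefficients when $f$ is integral. By \eqref{eq:E2}, the function $F=\sum_a\pi^{2a}f_a$ has the two expansions
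\begin{equation}
F(\tau)=\sum_{n\ge0}A_n(\pi^2)z^n,
\qquad
F(-1/\tau)=\tau^{12L}\sum_{n\ge0}B_n(\pi i\tau)z^n.
\label{eq:two}
\end{equation}

\subsection*{Arithmetic}

We begin with the number of unknowns and the size of the coefficients.

\begin{lemma}
\label{lem1}
We have $\rho(\cS)L\le\dim V_{\cS}\le\rho(\cS)(L+1)$.
\end{lemma}

\begin{proof}
The space of modular forms of even weight $w\ge0$ has dimension $w/12+\theta(w)$, where
$$
\theta(w)=1,\ -\tfrac16,\ \tfrac23,\ \tfrac12,\ \tfrac13,\ \tfrac16
\quad\text{for}\quad w\equiv0,\ 2,\ 4,\ 6,\ 8,\ 10\pmod{12}.
$$
To obtain $\dim V_a$ we sum this over the positive weights $w=12L+2j$ with $|j|\le a$. The terms $w/12$ add up to $(2a+1)L$. Moreover, $\theta(12L)=1$ and $0\le\theta(12L+2j)+\theta(12L-2j)\le2$. Hence $(2a+1)L\le\dim V_a\le(2a+1)(L+1)$.
\end{proof}

\begin{lemma}
\label{lem2}
Let $x_0=1-1/(14N^2)$. If $f\in V_{\cA}$, $\|f\|\le1$ and $0\le n\le14N^2L$, then
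$$
\sum_{j\ge n}\|A_j\|_1\,x_0^{j-n}\le N^{52L}
\quad\text{and}\quad
\sum_{j\ge n}\|B_j\|_1\,x_0^{j-n}\le N^{52L}.
$$
\end{lemma}

\begin{proof}
Put $\Omega(z)=80(1-z)^{-3}$. Since $\sigma_{w-1}(j)\le j^w\le w!\binom{j+w}w$, the series
$$
7+24\sum_{j\ge1}\sigma_1(j)z^j,\qquad E_4,\qquad E_6
$$
are majorized coefficientwise by $\Omega$, $\Omega^2$, $\Omega^3$, respectively. Thus, if $f$ is a basis monomial of $V_a$, both $\sum_j\|A_j\|_1z^j$ and $\sum_j\|B_j\|_1z^j$ are majorized by $\Omega^{6L+a}$, and hence by $\Omega^{7L}$.

For general $f$ with $\|f\|\le1$, the absolute values of the coordinates sum to at most $\sqrt{\rho(L+1)}\le2^L$. Also $x_0^{-n}\le4^L$. Each of the two sums is therefore at most
$$
8^L\,\Omega(x_0)^{7L}=\bigl(8\cdot219520^7\,N^{42}\bigr)^L\le N^{52L},
$$
because $8\cdot219520^7<10^{40}\le N^{10}$.
\end{proof}

The next lemma limits how many conditions a nonzero $f$ can satisfy at the two cusps together. For nonempty $\cS\subset\cA$ set
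$$
m(\cS)=\frac{\rho(\cS)L-2T\max\cS}{r(\cS)}.
$$

\begin{lemma}
\label{lem3}
Let $f\in V_{\cA}$ be nonzero and let $\cS=\{a:f_a\ne0\}$. If $B_j=0$ for all $j<T$ and $A_j\in\cU$ for all $j<n$, then
$$
n\le m(\cS)+\frac{\rho^2}{12}.
$$
\end{lemma}

\begin{proof}
Let $\cO$ be the ring of functions of $z$ holomorphic in the unit disc, regarded as $1$-periodic functions of $\tau$. The function $\tau$ is transcendental over $\cO$, so every nonzero element of $\cO[\tau]$ has a well-defined degree. Let $\mathrm{SL}_2(\mathbb Z)$ act by $(g|\gamma)(\tau)=(c\tau+d)^{-12L}g(\gamma\tau)$. By \eqref{eq:E2},
$$
f_a|\gamma=(c\tau+d)^{2a}\,\Phi_a\biggl(E_2+\frac{6c}{\pi i(c\tau+d)},E_4,E_6\biggr).
$$
The right-hand side is a homogeneous polynomial of degree $2a$ in $(c,d)$ with coefficients in $\cO[\tau]$. So there is a linear map from the complex binary forms of degree $2a$ to $\cO[\tau]$ that sends $(cu+dv)^{2a}$ to $f_a|\gamma$ for every $\gamma$.

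These powers span the space of binary forms, and the bottom row of $\gamma\gamma'$ is $(c,d)\gamma'$. Hence the map is equivariant. The representation of $\mathrm{SL}_2(\mathbb Z)$ on binary forms of degree $2a$ is irreducible and has determinant~$1$. For $a\in\cS$ the map is nonzero, so its image $\cW_a$ is a copy of that representation. Different $a$ give non-isomorphic representations. Consequently the sum
$$
\cW=\sum_{a\in\cS}\cW_a\subset\cO[\tau]
$$
is direct and has dimension $\rho'=\rho(\cS)$.

Let $W\ne0$ be the Wronskian, with respect to $\tau$, of a basis of $\cW$. Applying $|\gamma$ to every basis element turns the Wronskian into
$$
(c\tau+d)^{-12L\rho'-\rho'(\rho'-1)}\,W(\gamma\tau).
$$
It also leaves the Wronskian unchanged, since $\gamma$ acts on $\cW$ with determinant~$1$. Being a periodic element of $\cO[\tau]$, the function $W$ lies in $\cO$. Thus $W$ is a modular form of weight $12L\rho'+\rho'(\rho'-1)$.

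We now choose the basis. First, let $\lambda$ be a linear functional on $\mathbb R^{\cS}$ that vanishes on $\cU\cap\mathbb R^{\cS}$. Then
$$
\sum_{a\in\cS}\lambda(X^a)f_a=\sum_{j\ge0}\lambda(A_j)z^j\in z^n\cO.
$$
The $f_a$ with $a\in\cS$ are linearly independent, so this produces $r(\cS)$ independent elements of $\cW\cap z^n\cO$.

Second, by \eqref{eq:two}, the element $\tau^{-12L}F(-1/\tau)$ of $\cW$ lies in $z^T\cO[\tau]$. With $b=\max\cS$, its degree is exactly $2b$, the leading coefficient being $\pi^{2b}f_b$. The operator $g(\tau)\mapsto g(\tau+1)-g(\tau)$ preserves both $\cW$ and $z^T\cO[\tau]$, and it lowers a positive degree by exactly one. Hence $\cW\cap z^T\cO[\tau]$ contains elements of degrees $1,2,\dots,2b$.

The two families together are linearly independent, as their degrees show. Complete them to a basis of $\cW$. Differentiation preserves each $z^j\cO[\tau]$, so $W$ vanishes at $z=0$ to order at least $r(\cS)n+2bT$. Therefore
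$$
r(\cS)n+2bT\le L\rho'+\frac{\rho'(\rho'-1)}{12},
$$
and the lemma follows on dividing by $r(\cS)\ge1$.
\end{proof}

From now on, $\cS$ is a fixed nonempty subset of $\cA$ for which $m(\cS)$ is \emph{largest}. Put
$$
m=m(\cS),\qquad r=r(\cS),\qquad M=\Bigl\lfloor m+\frac{\rho^2}{12}\Bigr\rfloor+1,
$$
and consider the decreasing sequence of lattices
$$
\Lambda_n=\{f\in V_{\cS}\ \text{integral}:\ B_j=0\ \text{for}\ j<T,\quad A_j\in\cU\ \text{for}\ j<n\}.
$$
The conditions are linear with rational coefficients, so the real span $\mathbb R\Lambda_n$ consists of all their real solutions.

Let $\cP$ be the orthogonal complement of $\cU\cap\mathbb R^{\cS}$ in $\mathbb R^{\cS}$; it has dimension $r$. Let
$$
\varphi_n\colon\mathbb R\Lambda_n\to\cP
$$
send $f$ to the orthogonal projection of $A_n$. Its kernel is $\mathbb R\Lambda_{n+1}$, so the number $r_n=\rank\Lambda_n-\rank\Lambda_{n+1}$ is at most $r$.

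\begin{lemma}
\label{lem4}
We have
$$
\Lambda_M=0,\qquad 4T\le M\le7\kappa NL,\qquad \dim V_{\cS}\le3hM.
$$
Moreover, $r_n=r$ for at least half of the indices $n=0,1,\dots,M-1$.
\end{lemma}

\begin{proof}
Lemma~\ref{lem3} and the maximality of $m$ give $\Lambda_M=0$. Since $2T\max\cA\le NDL\le\rho L/2$, we have
$$
M>m\ge m(\cA)\ge\frac{\rho L}{2h}.
$$
By Lemma~\ref{lem1} this gives $\dim V_{\cS}\le\frac32\rho L\le3hM$. It also gives
\begin{equation}
T\le\frac{\rho L}{8N}\le\frac m4
\quad\text{and}\quad
h\Bigl(\frac{\rho^2}{12}+1\Bigr)\le\frac{h\rho^2}8\le\frac{\rho L}{8h}\le\frac m4.
\label{eq:quarters}
\end{equation}
Hence $4T\le M\le\frac54m$. By \eqref{eq:kappa} we have $m\le5N|\cS|L/r\le5\kappa NL$, which proves the upper bound for~$M$.

The lattice $\Lambda_0$ is defined by $(2\max\cS+1)T$ linear equations. So Lemma~\ref{lem1} yields $\rank\Lambda_0\ge rm-T$, and by \eqref{eq:quarters}
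$$
\sum_{n<M}(r-r_n)=rM-\rank\Lambda_0\le r(M-m)+T\le\frac m2\le\frac M2.
$$
The summands are nonnegative integers, so at least half of them vanish.
\end{proof}

Note that $M\le7DNL\le14N^2L$, so Lemma~\ref{lem2} applies to every $n\le M$.

Let $Z_n$ be the orthogonal complement of $\mathbb R\Lambda_{n+1}$ in $\mathbb R\Lambda_n$. The map $\varphi_n$ is injective on $Z_n$. Denote by $\Delta_n$ the factor by which it multiplies $r_n$-dimensional volumes in $Z_n$, with $\Delta_n=1$ if $r_n=0$. We shall estimate the product of these factors from both sides.

\begin{proposition}
\label{prop1}
We have
$$
\prod_{n<M}\Delta_n\ge K^{\rank\Lambda_0-3hM}\,H^{-DM}.
$$
\end{proposition}

\begin{proof}
Write $\covol$ for the covolume of a lattice in its real span, with $\covol0=1$. The integer solutions of a system of independent homogeneous equations with integer coefficients form a lattice. It has the same covolume as the lattice of integer points in the span of the rows (see \cite{Sch67}), and by Hadamard's inequality this is at most the product of the norms of the rows. Each equation defining $\Lambda_0$ has norm at most $K$, by Lemma~\ref{lem2}. Selecting a maximal independent set of them, we obtain
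\begin{equation}
\covol\Lambda_0\le K^{\dim V_{\cS}-\rank\Lambda_0}\le K^{3hM-\rank\Lambda_0}.
\label{eq:covol}
\end{equation}

Fix $n<M$. Take $r_n$ vectors that complete a basis of $\Lambda_{n+1}$ to a basis of $\Lambda_n$, and let $v_1,\dots,v_{r_n}$ be their polynomials $A_n$. The projections of the chosen vectors to $Z_n$ span a parallelepiped of volume $\covol\Lambda_n/\covol\Lambda_{n+1}$. The projections of the $v_j$ to $\cP$ therefore span one of $\Delta_n$ times that volume.

The $v_j$ lie in $\mathbb R^{\cS}$ and are independent modulo $\cU\cap\mathbb R^{\cS}$, hence also modulo $\cU$. Together with the $X^bR$ for $b\in\cB$, they form a family of independent integer vectors, which spans a volume of at least~$1$. Replacing each $v_j$ by its projection to $\cP$ changes it by an element of $\cU$ and does not affect this volume. Since $\|X^bR\|\le H$ and $|\cB|\le D$, we conclude that
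$$
1\le\Delta_n\,\frac{\covol\Lambda_n}{\covol\Lambda_{n+1}}\,H^D.
$$
Multiply over $n<M$, and use $\Lambda_M=0$ and \eqref{eq:covol}.
\end{proof}

\subsection*{Analysis}

In this section we suppose that $R(\pi^2)$ is very small, possibly zero:
\begin{equation}
\varepsilon=|R(\pi^2)|\le e^{-2\pi\sqrt{TM}}.
\label{eq:small}
\end{equation}

Every $U\in\cU$ is then small at $\pi^2$. Indeed, write $U=RS$, with $\deg S\le2N$. The Mahler measure $\mathsf M$ is multiplicative and $\mathsf M(R)\ge1$, so the usual comparisons with norms give
$$
\|S\|_1\le4^N\,\mathsf M(S)\le4^N\,\mathsf M(U)\le4^N\|U\|.
$$
Since $4\pi^4<400$, it follows that
\begin{equation}
|U(\pi^2)|\le400^N\varepsilon\,\|U\|
\quad\text{for}\; U\in\cU.
\label{eq:U}
\end{equation}

\begin{lemma}
\label{lem5}
Assume \eqref{eq:small}. If $n<M$, $f\in\mathbb R\Lambda_n$ and $\|f\|\le1$, then
$$
|A_n(\pi^2)|\le Ke^{-\pi T}.
$$
\end{lemma}

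\begin{proof}
Put $\eta=\frac12\sqrt{T/M}$. Lemma~\ref{lem4} gives $1/(28N)\le T/M\le1/4$, so that $1/N\le\eta\le1/4$ and $e^{-2\pi\eta}\le x_0$. The choice of $\eta$ makes
\begin{equation}
\varepsilon\le e^{-\pi T/\eta}
\quad\text{and}\quad
2\pi M\eta=\frac{\pi T}{2\eta}.
\label{eq:eta}
\end{equation}

Split the first expansion in \eqref{eq:two} as $F(\tau)=G(z)+z^n\Psi(z)$, where
$$
G(z)=\sum_{j<n}A_j(\pi^2)z^j
\quad\text{and}\quad
\Psi(z)=\sum_{j\ge n}A_j(\pi^2)z^{j-n}.
$$
The function $\Psi$ is holomorphic in the unit disc, and $\Psi(0)=A_n(\pi^2)$. We have $|A_j(\pi^2)|\le\pi^{4N}\|A_j\|_1$ for all $j$, while \eqref{eq:U} applies to $A_j$ for $j<n$. As $\pi^{4N}\le400^N\le N^L$, Lemma~\ref{lem2} shows that
\begin{equation}
|\Psi(z)|\le N^{53L}
\quad\text{and}\quad
|G(z)|\le N^{53L}\varepsilon
\qquad\text{for}\;\Im\tau=\eta.
\label{eq:line}
\end{equation}

A better bound holds on the part of this line near the cusp $0$. Let $\tau=x+i\eta$ with $|x|\le\eta$, and put $\tau'=-1/\tau$. Then
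$$
|\tau'|\le\frac1\eta\le N
\quad\text{and}\quad
\Im\tau'=\frac\eta{x^2+\eta^2}\ge\frac1{2\eta},
$$
so $|e^{2\pi i\tau'}|\le e^{-\pi/\eta}\le x_0$. Also $|B_j(\pi i\tau')|\le(\pi N)^{4N}\|B_j\|_1\le N^L\|B_j\|_1$. Apply the second expansion in \eqref{eq:two} at $\tau'$. Since $B_j=0$ for $j<T$, Lemma~\ref{lem2} gives
$$
|F(\tau)|\le N^{12L}\cdot N^L\cdot N^{52L}\,e^{-\pi T/\eta}.
$$
Together with \eqref{eq:eta} and \eqref{eq:line}, this yields
$$
|\Psi(z)|\le e^{2\pi M\eta}\bigl(|F(\tau)|+|G(z)|\bigr)\le Ke^{-\pi T/(2\eta)}
\qquad\text{for}\;|x|\le\eta.
$$

So we gain the factor $e^{-\pi T/(2\eta)}$ on an interval of length $2\eta$, and $|\Psi|\le K$ on the rest of the line. By Jensen's inequality,
$$
\log|\Psi(0)|\le\int_{-1/2}^{1/2}\log\bigl|\Psi(e^{2\pi i(x+i\eta)})\bigr|\,\d x\le\log K-\pi T,
$$
as required.
\end{proof}

\begin{proposition}
\label{prop2}
Under assumption \eqref{eq:small}, we have
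$$
\prod_{n<M}\Delta_n\le K^{\rank\Lambda_0}\,e^{-3TM/2}.
$$
\end{proposition}

\begin{proof}
By Lemma~\ref{lem2} each $\varphi_n$ has operator norm at most $K$, so $\Delta_n\le K^{r_n}$. We improve this when $r_n=r$.

Evaluation at $\pi^2$ on $\mathbb R^{\cS}$ is the scalar product with the vector $\xi=(\pi^{2a})_{a\in\cS}$. Write $\xi=\xi'+\xi''$ with $\xi'\in\cP$ and $\xi''\in\cU\cap\mathbb R^{\cS}$. Then $\|\xi''\|^2=\langle\xi'',\xi\rangle\le400^N\varepsilon\|\xi''\|$ by \eqref{eq:U}. Since $M\ge4T$, assumption \eqref{eq:small} gives $\varepsilon\le e^{-4\pi T}$. Hence
$$
\|\xi''\|\le e^{-\pi T}
\quad\text{and}\quad
\|\xi'\|\ge\|\xi\|-\|\xi''\|\ge\tfrac12.
$$
For $f\in Z_n$ with $\|f\|\le1$, Lemmas~\ref{lem2} and~\ref{lem5} now give
$$
|\langle\varphi_n(f),\xi'\rangle|=|A_n(\pi^2)-\langle A_n,\xi''\rangle|\le2Ke^{-\pi T}.
$$

Suppose that $r_n=r$. Take an orthonormal basis of $Z_n$, and an orthonormal basis of $\cP$ beginning with $\xi'/\|\xi'\|$. In these bases $\varphi_n$ has a square matrix. Its first row has norm at most $4Ke^{-\pi T}\le Ke^{-3T}$, and its other rows have norm at most $K$. Hadamard's inequality gives $\Delta_n\le K^{r_n}e^{-3T}$.

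By Lemma~\ref{lem4} this applies to at least $M/2$ indices $n$, and $\sum_{n<M}r_n=\rank\Lambda_0$.
\end{proof}

\subsection*{New records}

If \eqref{eq:small} were true, Propositions~\ref{prop1} and~\ref{prop2} would give $\frac32T\le3h\log K+D\log H$. By \eqref{eq:hyp} and the choice of $L$, this would mean
$$
\tfrac38DL\le198\,hL\log N+D\log H\le\bigl(0.02+\tfrac13\bigr)DL,
$$
which is false. So \eqref{eq:small} fails. We have $2\pi\sqrt{TM}\le\pi L\sqrt{7\kappa ND}$ by Lemma~\ref{lem4}, as well as $L\le3(\log H+2h^2ND)$ and $3\pi\sqrt7<25$. This proves the following estimate.

\begin{proposition}
\label{prop3}
Let $R$, $N$, $\cA$, $\cB$ and $\kappa$ be as above, with $\|R\|_1\le H$, $D=|\cA|$ and $h=|\cA|-|\cB|$, and subject to \eqref{eq:hyp} and \eqref{eq:kappa}. Then
$$
\log|R(\pi^2)|>-25\sqrt{\kappa ND}\,\bigl(\log H+2h^2ND\bigr).
$$
\end{proposition}

It remains to choose the sets of exponents. Arithmetic progressions give the result in the title.

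\begin{theorem}
\label{th1}
Let $k,d\ge1$ be integers and $\lambda=\log(3kd)$. Every nonzero $Q\in\mathbb Z[x]$ of degree at most $d$ and length at most $H$ satisfies
$$
\log|Q(\pi^k)|>-1.9\cdot10^9\,d\sqrt k\,\lambda^{3/2}\bigl(\log H+2\cdot10^{10}\,kd^4\lambda^2\bigr).
$$
\end{theorem}

\begin{proof}
Removing a power of $x$ from $Q$ only decreases $|Q(\pi^k)|$. Constant polynomials are trivial, and the bound weakens as $d$ grows. So we may assume that $Q(0)\ne0$ and $\deg Q=d$.

Define $Q^*$ by $Q^*(x^2)=Q(x)Q(-x)$ and let $R(X)=Q^*(X^k)$. Then
$$
R(0)\ne0,\qquad \deg R=kd,\qquad \|R\|_1\le H^2,\qquad R(\pi^2)=Q(\pi^k)Q(-\pi^k).
$$
Take $\kappa=\lceil1.1\cdot10^5\lambda\rceil$, $D=\kappa d$, $N=kD$ and
$$
\cA=\{N+jk:0\le j<D\},\qquad \cB=\{N+jk:0\le j<D-d\},
$$
so that $h=d$. Using $\log\lambda\le\lambda-1$ and $\lambda\ge\log3$, we find
$$
\log N=\lambda-\log3+\log\kappa\le2\lambda+9.6\le11\lambda,
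$$
which gives \eqref{eq:hyp}.

To check \eqref{eq:kappa}, cut $\cA$ into $\kappa$ blocks of $d$ consecutive elements. In a nonzero multiple of $R$ the extreme exponents differ by at least $kd$, so the monomials of one block are independent modulo $\cU$. Any $\cS\subset\cA$ has at least $|\cS|/\kappa$ elements in some block, whence $r(\cS)\ge|\cS|/\kappa$.

Proposition~\ref{prop3}, with $H^2$ in place of $H$, now gives
$$
\log|R(\pi^2)|>-50\,d\sqrt k\,\kappa^{3/2}\bigl(\log H+kd^4\kappa^2\bigr).
$$
Here $50\kappa^{3/2}\le1.85\cdot10^9\lambda^{3/2}$ and $\kappa^2\le2\cdot10^{10}\lambda^2$. Subtracting $\log|Q(-\pi^k)|\le\log H+2kd$ completes the proof.
\end{proof}

For arbitrary exponents we use iterated sumsets instead. Their size grows polynomially, so at some step the relative increase must be small.

\begin{theorem}
\label{th2}
Let $n,s\ge1$ be integers and $g=10^6\log(3n)$. Every nonzero $P\in\mathbb Z[x]$ of degree at most $n$ and length at most $H$, with at most $s$ nonzero terms, satisfies
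$$
\log|P(\pi)|>-\sqrt n\,g^{2s}\bigl(\log H+n\,g^{6s}\bigr).
$$
\end{theorem}

\begin{proof}
We may assume that $P(0)\ne0$ and that $P$ has exactly $t+1$ terms, where $1\le t\le\min\{s-1,n\}$. Define $R$ by $R(x^2)=P(x)P(-x)$. Then $R(0)\ne0$, $1\le\deg R\le n$ and $\|R\|_1\le H^2$. Let $\cK_j$ be the set of sums of $j$ exponents of $R$, with repetitions allowed, so that $\{0\}=\cK_0\subset\cK_1\subset\cdots$. Put
$$
\nu=\lceil0.3\,g\rceil,\qquad J=t\nu^2,\qquad N=Jn.
$$

Twice an element of $\cK_J$ is a sum of $2J$ exponents of $P$. Hence
$$
|\cK_J|\le\binom{2J+t}t\le\bigl(e(2\nu^2+1)\bigr)^t\le(6\nu^2)^t<2^{t\nu}\le\Bigl(1+\frac1\nu\Bigr)^J.
$$
So there is an index $j<J$ with $|\cK_{j+1}|\le(1+1/\nu)|\cK_j|$. Take
$$
\cA=N+\cK_{j+1},\qquad \cB=N+\cK_j,\qquad \kappa=D=|\cA|.
$$
Then $h\le D/\nu$. With $\lambda=\log(3n)$ we have
$$
\log N\le2\log(n\nu)\le2(2\lambda+10.6)\le24\lambda\le10^{-4}\nu,
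$$
so \eqref{eq:hyp} holds.

We have $D\le(0.6\,g^2)^t$, $N\le ntg^2$ and $t\cdot0.36^t\le1$. Therefore $D^2N\le ng^{4t+2}$, and
$$
\sqrt{\kappa ND}\le\sqrt n\,g^{2s-1},\qquad h^2ND\le D^3N\le n\,g^{6s}.
$$
Proposition~\ref{prop3} gives $\log|P(\pi)P(-\pi)|>-50\sqrt n\,g^{2s-1}(\log H+ng^{6s})$. It remains to subtract $\log|P(-\pi)|\le\log H+2n$ and to note that $g>51$.
\end{proof}

\begin{remark}
The argument nowhere assumes that $\pi$ is transcendental. The number $\pi$ enters through the transformation law \eqref{eq:E2} alone.
\end{remark}

If $s=o(\log n/\log\log n)$, then $g^{6s}=n^{o(1)}$, and Theorem~\ref{th2} becomes \eqref{eq:sparse}. To get \eqref{eq:int}, apply Theorem~\ref{th1} to $Q=x-p$, where $p$ is the integer nearest to $\pi^k$, so that $\log H\le2k$.

Finally, apply Theorem~\ref{th1} to $Q=qx-p$ with $|\pi^k-p/q|\le1$. For fixed $k$ we may take $\log H=\log q+O(1)$, and so
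$$
\mu(\pi^k)\le1+1.9\cdot10^9\sqrt k\,\log^{3/2}(3k)\le2\cdot10^9\,\sqrt k\,\log^{3/2}(3k).
$$

\end{document}
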